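# Diffeomorphism Finiteness in Dimension Five under a Lower Curvature Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $D$ only finitely many simply connected closed smooth $5$-manifolds carry a metric with sectional curvature $\ge -1$ and diameter $\le D$. No volume bound is assumed. This answers, in dimension five, Tuschmann's question whether the upper curvature bound can be removed from his finiteness theorem. In dimension six it cannot be removed.

The main step is a uniform bound for the torsion of the second homology group. It also follows that homotopy group finiteness under a lower curvature bound and an upper diameter bound holds precisely in dimensions at most five.

## Introduction

We show that in dimension five a lower curvature bound and an upper diameter bound confine a simply connected closed manifold to a finite list:

**Theorem 1.** *For every $D$ there are only finitely many diffeomorphism types of simply connected closed smooth $5$-manifolds that carry a Riemannian metric with $\sec\ge -1$ and diameter $\le D$.*

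Neither the volume nor the maximum of the curvature is restricted. In particular, only finitely many simply connected closed $5$-manifolds admit nonnegative curvature. By Myers' theorem the same holds under the conditions $\sec\ge-1$ and $\operatorname{Ric}\ge\delta>0$.

Under a two-sided curvature bound, finiteness in dimensions below seven is due to Tuschmann [T] and to Fang and Rong [FR]. Tuschmann asked when the upper bound can be dropped. He expected a positive answer in dimension five, and observed that it would follow from a bound on the torsion of $H_2$.

For closed $m$-manifolds of diameter $\le D$, the closest earlier results are the following.

- The conditions $|\sec|\le C$ and $\operatorname{vol}\ge v$ give diffeomorphism finiteness (Cheeger [C]).
- So do the conditions $\sec\ge-1$ and $\operatorname{vol}\ge v$ (Grove, Petersen and Wu [GPW] for $m\ge5$; Pro and Wilhelm [PW] for $m=4$).
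- So do the conditions $|\sec|\le C$ and $\pi_1=0$, if $m\le6$ ([T], [FR]) or if $\pi_2$ is finite ([PT], [FR]).
- The condition $\sec\ge-1$ alone bounds the Betti numbers over every field (Gromov [G]).

Theorem 1 fails in every dimension $m\ge6$. This is shown by the nonnegatively curved sphere bundles over $S^4$ of Grove and Ziller [GZ] and their products with spheres. Sectional curvature cannot be replaced by Ricci curvature, because infinitely many simply connected rational homology $5$-spheres have positive Einstein metrics [BG]. Dimension four, where the question concerns smooth structures on finitely many homeomorphism types, is not treated here.

Gromov's theorem does not distinguish $\mathbb Z_2\oplus\mathbb Z_2$ from $\mathbb Z_n\oplus\mathbb Z_n$ for large $n$. The geometric content of Theorem 1 is that curvature does:

**Theorem 2.** *For every $D$ there is a number $N(D)$ such that $|\operatorname{Tor}H_2(M;\mathbb Z)|\le N(D)$ for each simply connected closed $5$-manifold $M$ with $\sec\ge-1$ and diameter $\le D$.*

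Our proof gives no explicit value for $N(D)$.

**Question.** Does Theorem 2 hold in every dimension?

The proof studies a convergent sequence through a Leray spectral sequence over its limit. The coefficient ring is chosen so that bounded torsion disappears and unbounded torsion survives. In dimension five torsion occurs in pairs, so it suffices to leave room for at most one large cyclic summand. This requires information on the singular fibers and on the degrees of the maps between them, which we obtain by blowing up and following rays that issue from a soul.

The blow-up method is that of Shioya and Yamaguchi [SY], [Y2], and the dimension bound for fibers is Kapovitch's [K1]. Spectral sequences for collapsing without extremal subsets appear in [P3] and [F]. Transport of rays along a soul, and polar sets in its spaces of directions, go back to the Riemannian soul theory and were used for Alexandrov spaces in [SY] and [L]. Lemma 6 below is related to the Riemannian results of Guijarro and Kapovitch [GK].

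## Proofs

**Proof of Theorem 1.** By [G] and Theorem 2, only finitely many groups occur as $H_2(M;\mathbb Z)$. By Barden's classification [B], each is realized by finitely many simply connected closed $5$-manifolds. ∎

**Corollary.** *Let $m\le5$, $i\ge2$ and $D$ be given. Only finitely many groups occur as $\pi_i$ of a closed $m$-manifold with finite fundamental group, $\sec\ge-1$ and diameter $\le D$. For $m\ge6$ this is false.*

*Proof.* The diameter of the universal cover is bounded in terms of $m$ and $D$ [KW, Theorem 7]. For $m=5$ apply Theorem 1. For $m\le4$, bounded Betti numbers allow only finitely many simply connected homotopy types. The bundles of [GZ] have finite cyclic $\pi_3$ of arbitrary order. ∎

We now fix the setting for Theorem 2. We then state a local structure theorem, deduce Theorem 2 from it, and finally prove the local theorem.

### Limits and fibers

Fix a free ultrafilter $\omega$ on $\mathbb N$. Convergence is taken along $\omega$, assertions about a sequence are meant for $\omega$-almost all $i$, and "bounded" means bounded independently of $i$.

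A *limit* is an Alexandrov space $X$ of dimension $k\ge1$ together with pointed oriented Riemannian $5$-manifolds $M_i\to X$ with $\sec\ge-1$. Completeness is required only on balls whose radii tend to infinity. Tangent cones of a limit are again limits. So are the asymptotic cone and the limits at infinity of a blow-up. To see this, one rescales the $M_i$, or moves their base points, sufficiently slowly. Countably many properties holding at each fixed stage persist under this diagonal procedure.

We use the foundations of Alexandrov geometry [BGP], [P1], [P2] and of gradient flows [Pe2]. A point is *regular* if its tangent cone is Euclidean. Tangent cones are isometric along the interior of a shortest path, and the regular points form a dense convex set [Pe1]. The points at which $X$ is not a manifold with boundary form a closed set of dimension $\le k-3$. We also need the following known facts.

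**(F1)** Let $x_i\to x\in X$. There is $r_x>0$ such that, for fixed $0<\rho<r\le r_x$, the distance from $x_i$ has no critical points between the radii $\rho$ and $r$. Thus the balls $B(x_i,r)$ have a homotopy type independent of $r$, and their closures are manifolds with boundary. We call this sequence the *fiber* $F_x$. It is also the fiber over the vertex of $T_xX$. For $y$ near $x$, inclusion gives a map $F_y\to F_x$.

The fiber has the homotopy type of a finite complex of dimension $\le5-k$ [K1], and its fundamental group is virtually nilpotent [FY]. If $k=5$, Perelman's stability theorem [K2] shows that $X$ is a manifold without boundary and that $F_x$ is contractible.

**(F2)** Let $X_0$ be the set of $(k,\delta)$-strained points, for a fixed small $\delta$. It is open and dense, and meets every connected open set in a connected set. Near a point of $X_0$, the lifted and smoothed strainer map is a proper submersion over a small cube ([Y1], [P2]). We call the resulting neighborhood $F\times I^k$ a *cube*.

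The connected closed oriented $(5-k)$-manifold $F$ is the *regular fiber*. Over $X_0$ the maps between fibers are homotopy equivalences. Thus every $x$ has a map $F\to F_x$, well defined up to equivalence and unchanged on passing to $T_xX$.

**(F3)** Applying the fibration theorems of [Y1] and [P2] over the tangent cone gives two local models.

- If $T_xX$ is a half-space, then $F\to F_x$ is equivalent to the boundary inclusion of a compact oriented $(6-k)$-manifold $P$.
- If $T_xX$ is the product of $\mathbb R^{k-2}$ with a cone over a circle, then $F_x$ is equivalent to a compact oriented $(7-k)$-manifold $B$ whose boundary $L$ fibers over that circle with fiber $F$. For $k=2$ one can take $B$ to be a small metric ball.

**(F4)** If $k\le4$, then either $F_x$ is contractible, or there are $p_i\to x$ and $\varepsilon_i\to0$ with the following properties [Y2, Theorem 3.2]. The distance from $p_i$ has no critical points between $2\varepsilon_i$ and a fixed radius. Every limit $Y$ of $(\varepsilon_i^{-1}M_i,p_i)$ is noncompact and nonnegatively curved, and has $\dim Y>k$.

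**(F5)** Such a space $Y$ has a soul $S$: a compact convex subset without boundary, which is the image of a $1$-Lipschitz deformation retraction. The distance from $S$ has no critical points outside $S$ ([P1], [SY]). Convex functions are constant on $S$. Since the distance from $\partial Y$ is concave, $S$ either lies in $\partial Y$ or is disjoint from it.

### Cohomology of a limit

Put
$$R=\mathbb Q\otimes\prod\nolimits_\omega\mathbb Z .$$
This is an integral domain containing $\mathbb Q$. Its finitely generated ideals are principal, and its units are the nonzero rationals. For a sequence of spaces $P=(P_i)$ write
$$H^q(P)=\mathbb Q\otimes\prod\nolimits_\omega H^q(P_i;\mathbb Z),$$
and similarly for homology. Torsion of bounded exponent disappears, while torsion of unbounded exponent becomes $R$-torsion. Exact sequences and Poincaré duality hold term by term. We write $H^q(P;\mathbb Z)$ and $H^q(P;\mathbb Z_2)$ for the ultraproducts without the factor $\mathbb Q$.

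As $X$ is an ANR, we can choose continuous Gromov–Hausdorff approximations $f_i:M_i\to X$. For compact $A\subset X$, let $H^q(M(A))$ be the direct limit of $H^q(f_i^{-1}U)$ over the neighborhoods $U$ of $A$. Let $\mathcal H^q$ be the sheaf associated with $U\mapsto H^q(f_i^{-1}U)$. Its stalk at $x$ is $H^q(F_x)$.

The Mayer–Vietoris spectral sequence of a finite open cover passes to the ultraproduct. Taking the direct limit over refinements gives a natural multiplicative spectral sequence
$$E_2^{pq}=H^p(A;\mathcal H^q)\ \Longrightarrow\ H^{p+q}(M(A)).\tag{1}$$
Here $\mathcal H^0=R$, and $\mathcal H^q=0$ for $q>5-k$. The same construction works for pairs, and with coefficients $\mathbb Z$ or $\mathbb Z_2$.

**Lemma 1.** *For $y$ close to $x$, the image of $\pi_1(F_y)$ in $\pi_1(F_x)$ has bounded index. Hence $H^1(F_x)\to H^1(F_y)$ is a split injection of free modules.*

*Proof.* This is a packing argument of the kind used in [KPT]. Put $r=r_x$ and assume $|xy|+r_y<r/10$. For each fixed $\rho>0$, the group $\pi_1(F_x)$ is generated by loops at $x_i$ of length $\le3\rho$. If the index exceeds $n$, then words of length $\le n$ in these loops represent $n$ different cosets.

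Take $\rho=r/(30n)$. In the universal cover of $B(x_i,r)$ we get $n$ disjoint lifts of $B(y_i,r_y)$ within distance $r/2$ of one lift of $x_i$. The Bishop–Gromov inequality bounds $n$ in terms of $r$ and $r_y$. ∎

**Lemma 2.** *Let $\mathcal G$ be a sheaf of $R$-modules on a compact metric space, with stalks $0$ or $R$. Suppose each generator of a stalk extends to a local section whose germs are all generators or zero. Then the cohomology of $\mathcal G$ is free. In particular, $H^*(A;\mathcal H^1)$ is free if $\mathcal H^1$ has rank $\le1$ on $A$.*

*Proof.* The generators and zeros form a subsheaf $\mathcal G_0$ of $\mathbb Q$-vector spaces, with $\mathcal G=\mathcal G_0\otimes_{\mathbb Q}R$. On a compact space cohomology commutes with direct sums. The last assertion follows from Lemma 1. ∎

**Lemma 3.** *Suppose that either $U=X$ and the $M_i$ are closed and simply connected, or $U=B(x,r_x)$ and $F_x$ is contractible. If $A\subset U$ is relatively closed and $\dim A\le k-3$, then $H^1(U\setminus A;\mathbb Z_2)=0$. In particular, the manifold part of $U$ is orientable.*

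*Proof.* Approximate a loop $c$ in $U\setminus A$ by $f_i\circ c_i$, for loops $c_i$ in $M_i$. These bound mod $2$ chains $z_i$ lying over a fixed compact subset of $U$.

Over a closed neighborhood of $A$ that avoids $c$, Poincaré duality turns $z_i$ into a compactly supported cohomology class of degree $3$. Since $\dim A+(5-k)\le2$, the relative form of (1) shows that this class vanishes over some smaller neighborhood. Hence $c_i$ bounds in $f_i^{-1}(U\setminus A)$, and $c$ bounds mod $2$ in $U\setminus A$. ∎

We say that a fiber is *of type* point, $S^1$, $S^2$ or $T^2$ if it has the $R$-cohomology ring of that space.

**Theorem 3.** *Let $X$ be a limit of dimension $k$, and let $x\in X$.*

(a) *If $k=4$, then $F_x$ is homotopy equivalent to a point or a circle. If $k=3$, it is equivalent to a point, a circle, or a closed surface with $\chi\ge0$.*

(b) *If $2\le k\le4$, then $H^{5-k}(F_x)$ is either zero or mapped isomorphically onto $H^{5-k}(F)=R$. It is zero if $x\in\partial X$.*

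(c) *Let $k=2$ or $3$, and let $T_xX$ be the product of $\mathbb R^{k-2}$ with a cone over a circle. In the notation of (F3), $\pi_1(L)\to\pi_1(B)$ is onto. The image of $\pi_1(F)$ is normal in $\pi_1(B)$, with cyclic quotient of bounded order $\mu(x)$. For the associated cover $\hat F_x$, the map $H^*(\hat F_x)\to H^*(F)$ is an isomorphism. If $k=3$, so is $H^*(F_x)\to H^*(F)$.*

(d) *Suppose that $k\ge2$, or that $k=1$ and $H^4(F_x;\mathbb Z_2)=0$. Then $H^q(F_x)=0$ for $q\ge4$, and $H^3(F_x)$ is $0$ or $R$. Moreover, $\chi(F_x)=0$ unless $F_x$ is of type point or $S^2$. If $k\ge2$ and $H^3(F_x)=0$, then $F_x$ is of type point, $S^1$, $S^2$ or $T^2$.*

(e) *If $k=2$, $x\in\partial X$, and $y\in\partial X$ is close to $x$, then $H^2(F_x)\to H^2(F_y)$ is zero or an isomorphism.*

### Proof of Theorem 2

Suppose there are manifolds $M_i$ as in the theorem with $|\operatorname{Tor}H_2(M_i;\mathbb Z)|\to\infty$. Scale them up to diameter $D$. They converge to a compact space $X$ of dimension $k\ge1$. It is simply connected, because loops in $X$ can be lifted approximately.

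By [G], the number of generators of $H_2(M_i;\mathbb Z)$ is bounded. By [B], its torsion subgroup has the form $G\oplus G$ or $G\oplus G\oplus\mathbb Z_2$. Since $\operatorname{Tor}H^3\cong\operatorname{Tor}H_2$, the module $H^3(M)$ contains $(R/n)^2$ for some $n$ that is neither zero nor a unit.

This module is not cyclic, whereas a finitely generated submodule of a cyclic $R$-module is cyclic. We therefore reach a contradiction once we prove:

$(*)$ *$H^3(M)$ has a finite filtration whose quotients are torsion-free, except for at most one, which is cyclic.*

**The case $k=5$.** Here $H^3(M)=H^3(X;\mathbb Q)\otimes R$ is free.

**The case $k=4$.** By Lemma 3 the manifold part of $X$ is orientable. Each space of directions is therefore an orientable $3$-manifold, either closed with finite fundamental group or contractible with boundary. So $X$ is an oriented rational homology manifold with boundary, and
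$$H^3(X,\partial X;\mathbb Q)\cong H_1(X;\mathbb Q)=0 .$$

By (a) and (b), the fibers over $\partial X$ are contractible. Hence the composite
$$H^3(X;R)\to H^3(M)\to H^3(M(\partial X))=H^3(\partial X;R)$$
is injective. Thus $E_\infty^{3,0}=H^3(X;R)$ is free. The only other term in degree three is $E_\infty^{2,1}\subset H^2(X;\mathcal H^1)$, which is torsion-free by Lemma 2.

**The case $k=3$.** Lemma 3 excludes cone points over $\mathbb{RP}^2$, so $X$ is a simply connected $3$-manifold, possibly with boundary. The term $E_\infty^{3,0}$ is cyclic. The term $E_\infty^{1,2}\subset H^1(X;\mathcal H^2)$ is torsion-free by (b) and Lemma 2. It remains to treat
$$E_\infty^{2,1}=H^2(X;\mathcal H^1)/d_2H^0(X;\mathcal H^2).$$

Let $V$ be the set of interior points at which $H^1(F_x)\to H^1(F)$ is not an isomorphism. By Lemma 1 it is closed in the interior. By (c), tangent cones at points of $V$ contain no line. For each $\delta>0$ only finitely many points fail to be $(1,\delta)$-strained, so $V$ is countable.

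Consequently $U=\operatorname{int}X\setminus V$ is simply connected, and $\mathcal H^1$ is constant on $U$. Poincaré duality gives $H^2_c(U;\mathcal H^1)=0$. Hence $H^2(X;\mathcal H^1)$ embeds in
$$H^2(\partial X\cup V;\mathcal H^1)=H^2(\partial X;\mathcal H^1).$$
By (a) and (b), $\mathcal H^1$ has rank $\le1$ on $\partial X$, so this module is free.

If $\partial X=\emptyset$, it follows that $E_\infty^{2,1}=0$. Otherwise $H^0(X;\mathcal H^2)=0$, by (b) and the connectedness of $X_0$. In both cases $E_\infty^{2,1}$ is torsion-free.

**The case $k=2$.** Now $X$ is a sphere or a disk, and $V=\operatorname{int}X\setminus X_0$ is finite. Let $\Gamma$ be the quotient of $\pi_1(X\setminus V)$ by the relations $c_x^{\mu(x)}=1$, where $c_x$ is a small loop around $x\in V$.

Remove from $M_i$ the balls $B$ over the points of $V$. The map $f_i$ induces a surjection from the fundamental group of the remainder onto $\Gamma$. By (c), its restriction to each $\pi_1(L)$ factors through $\pi_1(B)$. So it extends to $\pi_1(M_i)$ by van Kampen's theorem, and $\Gamma=1$.

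By (c), the monodromy of $\mathcal H^q$ around $x$ has order dividing $\mu(x)$, and the stalk at $x$ consists of its invariants. The monodromy factors through $\Gamma$, so every $\mathcal H^q$ is constant on $\operatorname{int}X$. By (b), $E_\infty^{0,3}$ embeds in $H^3(F)=R$. We claim that $H^1(X;\mathcal H^2)$ is torsion-free and that $H^2(X;\mathcal H^1)$ is cyclic.

If $X$ is a sphere, then $H^1(X;\mathcal H^2)=0$. As $H^1(M)=0$, the free module $H^1(F)$ injects into $H^2(X;R)=R$. So $H^2(X;\mathcal H^1)=H^1(F)$ is cyclic.

Let $X$ be a disk. Then $H^1(X;\mathcal H^2)$ embeds in $H^1(\partial X;\mathcal H^2)$, which is free by (b), (d), (e) and Lemma 2. Also $H^2(X;\mathcal H^1)$ is a quotient of $H^2_c(\operatorname{int}X;\mathcal H^1)=H^1(F)$.

Choose $y\in\partial X$ whose tangent cone is a half-plane, and let $P\simeq F_y$ be as in (F3). An element of $H^1(F_y)$ extends over a half-disk neighborhood $O$ of $y$, and $H_c^2(O;R)=0$. Its image in $H^1(F)$ therefore maps to zero in $H^2(X;\mathcal H^1)$. So the latter is a quotient of
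$$H^1(F)/H^1(P)\subset H^2(P,F)\cong H_2(P).$$
By (b) and (d), $H_2(P)$ is $0$ or $R$. This proves the claim.

**The case $k=1$.** Here $X$ is an interval and $M=P_+\cup_FP_-$, where $P_\pm$ are equivalent to the fibers over the endpoints. We have
$$H^4(P_\pm;\mathbb Z_2)\cong H_1(M,P_\mp;\mathbb Z_2)=0,$$
so (d) applies to both pieces.

The module $H^3(P_-)\cong H_2(M,P_+)$ is $0$ or $R$ and maps onto $H_1(P_+)$. Hence $b_1(P_+)\le1$. By (d), either $P_+$ is of type point or $S^2$, or $b_2(P_+)=b_1(P_+)+b_3(P_+)-1\le1$. As $H^3(P_+)$ is torsion-free, so is $H_2(P_+)$. Thus $H_2(P_+)$ is cyclic, and the exact sequence
$$H_2(P_+)\cong H^3(M,P_-)\to H^3(M)\to H^3(P_-)$$
proves $(*)$. ∎

### Proof of Theorem 3

**Step 1. Blowing up, and the proof of (a).** Apply (F4). If the soul of $Y$ is a point $s$, then $F_x\simeq F_s$ by (F5), and we repeat the construction at $s$. The dimension increases each time. So either $F_x$ is contractible, or we arrive at a blow-up
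$$Y=\lim(\varepsilon_i^{-1}M_i,p_i),\qquad p_i\to x,\quad\varepsilon_i\to0,$$
whose soul $S$ has dimension $l\ge1$. The lifted metric neighborhoods of $S$ include into $F_x$ by homotopy equivalences. In particular $H^*(F_x)=H^*(M(S))$.

We keep this notation throughout. Put $t=5-\dim Y$. Let $C$ be the asymptotic cone of $Y$ and $F'$ its regular fiber. The fiber over the vertex of $C$ is $F_x$.

**Lemma 4.**

(i) *We have $k\le\dim C\le\dim Y-l$.*

(ii) *The map $F'\to F_x$ factors up to homotopy through $F\to F_x$.*

(iii) *If $\dim C=k$, these two maps are equivalent. If also $\dim Y=5$, then $H^2(F)$ is torsion-free.*

*Proof.* At a regular point $a$ of $S$ we have $T_aY=T_aS\times N_a$. Busemann functions are constant on $S$, so all rays from $a$ are tangent to $N_a$. Their directions map onto the unit sphere of $C$ by a $1$-Lipschitz map. Hence $\dim C\le\dim Y-l$.

Contracting shortest paths toward $p_i$ maps a rescaled ball into any smaller rescaled ball. By Toponogov's theorem, this decreases distances by at most a fixed factor. Thus every limit of $(\lambda_i^{-1}M_i,p_i)$ with $\varepsilon_i\ll\lambda_i\ll1$ has dimension between $k$ and $\dim C$. The packing numbers of its unit ball are uniformly bounded below by those of a $k$-dimensional ball. This proves (i).

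For (ii), take $y\in X_0$ near $x$, and shortest paths $\gamma_i$ from $p_i$ to lifts $y_i$ of $y$. Let $\lambda_i$ be the scale defining $C$. For small fixed $\eta$, the ball $B(\gamma_i(\lambda_i),\eta\lambda_i)$ contains a copy of $F'$. The gradient flow of $\frac12\operatorname{dist}_{p_i}^2$ carries $\gamma_i(\lambda_i)$ to $y_i$, with Lipschitz constant at most $\mathrm{const}\cdot|p_iy_i|/\lambda_i$. It therefore deforms this ball, inside $F_x$, into a cube around $y_i$.

In (iii), the intermediate limits form a compact family of $k$-dimensional spaces. Their unit balls thus contain points with strainers of one fixed length. Use cubes of a fixed relative size built on such strainers.

For any sequence of intermediate scales $\lambda_i$, these cubes exist at the scales $\lambda_i$ and $2\lambda_i$, and all of them are equivalent over $F_x$. Indeed, any two converge into the connected strained part of the same limit. For almost all $i$ this holds simultaneously at all scales between those defining $C$ and $T_xX$, since otherwise we could choose a bad $\lambda_i$ for each $i$. Repeatedly doubling the scale now identifies $F'$ with $F$.

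This conclusion holds however slowly we pass from $Y$ to $C$. So $F$ is already realized by a cube at a fixed scale of $Y$. If $\dim Y=5$, choose a compact set $A\subset Y$ between two concentric such cubes. Then $H^2(F)$ is a summand of the free module $H^2(M(A))=H^2(A;R)$. ∎

If $l=1$, the universal cover of $Y$ splits off a line covering $S$. The resulting circle-valued coordinate lifts to a fibration of a neighborhood of $S$. Hence $F_x$ is equivalent to the mapping torus of a self-equivalence of $F_s$, $s\in S$, and the sheaves $\mathcal H^q$ are locally constant on $S$. If $\dim Y=5$, stability gives $F_x\simeq S$. Since $l\le\dim Y-k$, these two observations prove (a), first for $k=4$ and then for $k=3$.

**Step 2. Boundary points and points of codimension two.** The second assertion of (b) follows from the first. Indeed, every $x\in\partial X$ is a limit of points $y$ whose tangent cone is a half-space. By (F3), the fundamental class of $F$ vanishes in $F_y$, and hence in $F_x$. For $k=4$, the first assertion of (b) follows from Lemma 1.

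Now let $2\le k\le4$, and let $T_xX$ be the product of $\mathbb R^{k-2}$ with a cone over a circle. The manifold $B$ has dimension $7-k$ and homotopy dimension $\le5-k$. Duality in its universal cover shows that $\pi_1(L)\to\pi_1(B)$ is onto. The image of $\pi_1(F)$ is therefore normal with cyclic quotient. The order $\mu$ of this quotient is bounded by Lemma 1.

The associated covers converge to the $\mu$-fold cover of $T_xX$ branched along its axis. This limit has regular fiber $F$, and its fiber over the vertex is $\hat F_x$.

In the cover $\hat B$, the group $\pi_1(F)$ maps onto $\pi_1(\hat B)$. So some loop in $\partial\hat B$ that winds once around the base circle bounds a disk in $\hat B$. The Poincaré dual of this disk evaluates to $\pm1$ on $F$. Thus
$$H^{5-k}(\hat F_x;\mathbb Z)\to H^{5-k}(F;\mathbb Z)\quad\text{is onto.}\tag{2}$$
In particular, for $k=4$ the fiber at such a point is a circle.

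**Step 3. The structure along the soul.**

**Lemma 5.** *Let $\dim Y\ge4$ and $l\ge2$. If $S$ has codimension one, assume that $S\subset\partial Y$. Then $S$ is a closed manifold of dimension $2$ or $3$. The sheaf $\mathcal H^1|_S$ is either zero or a local system of rank one, and the latter occurs only for $(\dim Y,l)=(4,2)$.*

*Proof.* For $s\in S$, put
$$\Sigma=\Sigma_sY,\qquad\Sigma'=\Sigma_sS,\qquad\Sigma''=\{\xi\in\Sigma:|\xi\Sigma'|\ge\pi/2\}.$$
The components of $\Sigma''$ are convex. We use Theorem A of Rong and Wang [RW]. It says that compact convex subsets of $\Sigma$ at distance $\ge\pi/2$, one of them without boundary, have dimensions summing to at most $\dim\Sigma-1$. If equality holds and neither has boundary, then $\Sigma$ is a finite quotient of a join, with these subsets as the images of the factors. In particular, $\dim\Sigma''\le\dim Y-l-1$.

Blowing up the retraction in (F5) gives a $1$-Lipschitz retraction $T_sY\to T_sS$. If it sends $v$ to the vertex, then $|v-w|\ge|w|$ for all $w\in T_sS$. Letting $w$ tend to infinity shows that $v$ lies in the cone over $\Sigma''$. Consequently
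$$\Sigma\setminus\Sigma''\ \text{ retracts onto }\ \Sigma'.\tag{3}$$

If $\dim Y=5$, or if $\dim Y=4$ and $S\subset\partial Y$, all fibers over $S$ are contractible. We then only need to exclude $l=3$ with $\Sigma'=\mathbb{RP}^2$. In that case the cone over $\Sigma''$ has codimension at least three in $T_sY$. Lemma 3 contradicts (3).

There remains the case $\dim Y=4$, $l=2$, $S\cap\partial Y=\emptyset$. By (a) and Lemma 1, it suffices to show that no $F_s$ is contractible. Suppose one is. By Lemma 3, $\Sigma$ is a closed orientable $3$-manifold, and hence a rational homology sphere.

As $\Sigma'$ is a circle, (3) and Alexander duality give $H^1(\Sigma'';\mathbb Q)\ne0$. So $\Sigma''$ has a component that is a circle, and the equality case of [RW] applies. Every $\xi\in\Sigma$ lies on one of the two circles or on a shortest path between them. It is therefore an interior point of a shortest path.

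The tangent cone of $T_sY$ at $\xi$ thus splits off $\mathbb R^2$, and Step 2 gives $F_\xi\simeq S^1$. Hence $\mathcal H^1$ is a local system of rank one on $\Sigma$, and (1) gives $\chi(M(\Sigma))=0$. But $M(\Sigma)$ has the cohomology of the boundary of a compact $5$-manifold equivalent to $F_s$. So $\chi(M(\Sigma))=2\chi(F_s)=2$, a contradiction. ∎

**Step 4. Souls of the largest possible dimension.**

**Lemma 6.** *Let $k=2$ or $3$, and suppose that $\dim Y=k+l$. There are a limit $\mathbb R^k\times Z$ with $Z$ compact of dimension $l$, a continuous map $\pi:Z\to S$, and an integer $m\ge1$ with the following properties.*

(i) *There is a continuous map $\sigma:S\to\operatorname{Sym}^mZ$ such that $\sigma(s)$ has support $\pi^{-1}(s)$. For a dense set of $s$, this support consists of $m$ points.*

(ii) *We have $H^*(M(Z))=H^*(F)$. The restriction $H^*(F_x)\to H^*(F)$ is induced by a morphism of the spectral sequences (1) covering $\pi$, also with integer coefficients. At a regular point $z_0$ of $Z$, the map of stalks is the restriction from $F_{\pi(z_0)}$ to the regular fiber of $Y$.*

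For a local system $\mathcal L$ on $S$, summation over $\sigma(s)$ defines a sheaf map $\pi_*\pi^*\mathcal L\to\mathcal L$. So (i) gives a transfer
$$\tau:H^*(Z;\pi^*\mathcal L)\to H^*(S;\mathcal L),\qquad\tau\circ\pi^*=m .$$

*Proof.* By Lemma 4, $\dim C=k$, and we may identify $F'$ with $F$. By Lemma 5, $S$ is a closed manifold.

*Transport of rays.* Fix a regular point $a$ of $S$. The directions of rays from $a$ lie in the $(k-1)$-dimensional space of normal directions. They map onto the unit sphere of $C$, which has the same dimension, by a Lipschitz map. By the coarea inequality, some regular point $\xi$ of this sphere is represented by only finitely many rays from $a$.

Let $\gamma_0$ be one of them, and let $b$ be its convex Busemann function, with $b(\gamma_0(u))=u$. It vanishes on $S$. Call a ray $\gamma$ issuing from $S$ *calibrated* if $b(\gamma(u))=u$ for all $u$. Calibrated rays from $a$ represent $\xi$, so there are finitely many.

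If $\gamma$ is calibrated and $y\in S$, the function $|y\gamma(u)|^2-u^2$ is concave and nonnegative on $[0,\infty)$. It is therefore nondecreasing, and
$$|y\gamma(u)|^2\ge|y\gamma(0)|^2+u^2.\tag{4}$$

Let $s,s'$ be regular points of $S$, joined by a shortest path in $S$ with initial vector $v$, where $|v|=|ss'|$. Let $\gamma$ be a calibrated ray from $s$. Its direction $\nu$ is normal to $S$. The gradient exponential map $\operatorname{gexp}_s$ is $1$-Lipschitz and agrees with $\exp_s$ along shortest paths [Pe2]. Put
$$\varphi(h,u)=\operatorname{gexp}_s(hv+u\nu),\qquad0\le h\le1,\quad u\ge0 .$$
Comparison with $\gamma(T)$ gives
$$b(\varphi(h,u))\ge\lim_{T\to\infty}\big(T-|hv+(u-T)\nu|\big)=u .$$
Thus every $\varphi(h,\cdot)$ is a calibrated ray. Call $\gamma'=\varphi(1,\cdot)$ the *transport* of $\gamma$.

By (4), $\varphi$ maps the diagonal from $(1,0)$ to $(0,u)$ to a shortest path from $s'$ to $\gamma(u)$. Let $v'$ be the initial vector of the reversed path in $S$, and $\nu'$ the direction of $\gamma'$. Since $\varphi$ is $1$-Lipschitz, the angles of the diagonal with $v'$ and $\nu'$ are at most the Euclidean ones, whose sum is $\pi/2$. Its initial vector in $T_{s'}S\times N_{s'}$ is therefore $v'+u\nu'$.

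It follows that transporting $\gamma'$ back gives $\gamma$. So transport is bijective. It moves rays by at most $|ss'|$ in the metric $d(\gamma,\gamma')=\sup_u|\gamma(u)\gamma'(u)|$.

*The space $Z$.* Consider all rays obtained from $\gamma_0$ by repeated transport. The same finite number $m$ of them issues from each regular point of $S$. Let $\hat S$ be their closure with respect to $d$, and put $\pi(\gamma)=\gamma(0)$. The $m$-valued map $\sigma$ so defined on the regular points is $1$-Lipschitz, and extends to $S$. Thus $\hat S$ is compact and satisfies (i).

The gradient flow of $-b$ is $1$-Lipschitz and runs backward along calibrated rays. Hence $|\gamma(u)\gamma'(u)|$ increases to $d(\gamma,\gamma')$, uniformly on $\hat S$ by Dini's theorem. Choose $T_j\to\infty$ such that $(Y,\gamma_0(T_j))$ converges. As $\xi$ is regular, the limit splits as $\mathbb R^k\times Z$ with $\dim Z\le l$. It contains $\hat S$ isometrically.

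Let $\lambda$ be a linear function on $\mathbb R^k$. The paths $h\mapsto\varphi(h,\cdot)$ are shortest in $\hat S$, so $\lambda$ is affine along them. Hence
$$s\mapsto\sum_{\gamma\in\sigma(s)}\lambda(\gamma)^2$$
is convex along shortest paths between regular points, and by continuity on all of $S$. It is therefore constant. So $\lambda$ is unchanged by transport, and $\hat S\subset\{0\}\times Z$.

The transfer, applied to the rational orientation system of $S$, shows that $\hat S$ has nonzero cohomology in degree $l$. Now $Z$ contains a dense connected open manifold whose complement has smaller dimension. So no proper compact subset of $Z$ has such cohomology. Hence $\hat S=Z$ and $\dim Z=l$.

*Proof of (ii).* Move the base points of $\varepsilon_i^{-1}M_i$ slowly along the lifts of $\gamma_0(T_j)$. Choose strainers at $\xi$ whose errors tend slowly to zero. The lifted strainer maps converge to the projection $\mathbb R^k\times Z\to\mathbb R^k$.

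Their fiber $F$ is connected and $Z$ is compact, so this fiber lies near $\{0\}\times Z$. The preimages of small cubes are then cofinal with the lifted neighborhoods of $Z$. This gives $H^*(M(Z))=H^*(F)$.

Lift $-b$ by distance functions from far points of $\gamma_0$, shifted by constants. Their gradient flows converge to that of $-b$. If $j=j(i)$ grows slowly enough, the time-$T_j$ maps are $2$-Lipschitz near the new base points. They are homotopic in $F_x$ to the inclusions, and they converge on $Z$ to $\pi$. They therefore induce the required morphism of spectral sequences.

Finally, let $z_0=\gamma$ be a regular point of $Z$. For large $j$, the points $\gamma(T_j)$ have full strainers of a definite length. So $F_{z_0}$ is the regular fiber of $Y$. Tangent cones are isometric along $\gamma((0,\infty))$, so this open ray lies in $Y_0$. The flow thus carries the regular fiber through cubes along $\gamma$ into $F_{\gamma(0)}$, as asserted. ∎

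**Step 5. Proof of (b).** We treat $k=3$ and then $k=2$. By (1) and Lemma 4, $H^{5-k}(F_x)$ vanishes unless $\dim Y=k+l$. In that case it equals $H^l(S;\mathcal L)$, where $\mathcal L=\mathcal H^t|_S$. By Step 1 and Lemma 5, $\mathcal L$ is zero or a local system of rank one.

Assume that $H^l(S;\mathcal L)\ne0$, and consider the morphism $\pi^*\mathcal L\to\mathcal H^t|_Z$ of Lemma 6. Statement (b) is already known for limits of dimension $\dim Y$; for $t=0$ it is not needed. So this morphism is an isomorphism at $z_0$, and hence on the connected strained part of $Z$, where both sheaves are locally constant.

That part is dense. Applying (b) to $\mathbb R^k\times Z$ shows that the morphism is an isomorphism everywhere. By the transfer, the map
$$H^{5-k}(F_x)=H^l(S;\mathcal L)\to H^l(Z;\pi^*\mathcal L)=H^{5-k}(F)=R$$
is split injective. It is therefore an isomorphism.

**Step 6. Proof of (c).** Again we treat $k=3$ first. Pass to the cover constructed in Step 2, and write $F_x$ for $\hat F_x$ for the moment. By (2) we are in the situation of Step 5, and the transfer is an isomorphism in top degree.

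We claim that $m=1$. The integral group $H^{5-k}(F_x;\mathbb Z)$ is the top cohomology of $S$ with coefficients in the integral version of $\mathcal H^t$. That sheaf is a quotient of a sum of constant sheaves extended by zero from small balls. So the group is generated by classes $w$ coming from the compactly supported cohomology of such balls. By Lemma 6(i), we may shrink the balls so that they are evenly covered by $m$ sheets.

The restriction of $w$ to $F$ is then a sum $w_1+\dots+w_m$ of integral classes, one for each sheet. Each $w_j$ has transfer $w$, so they are all equal. Thus the image of the map in (2) is divisible by $m$. Hence $m=1$, and $\pi$ is a homeomorphism.

If $t\le1$, Step 5 shows that the morphism in Lemma 6 is an isomorphism on all the sheaves $\mathcal H^q$. If $t=2$, then $\dim Y=3$ and $S$ and $Z$ are circles. By (b), $S$ avoids $\partial Y$, so its points satisfy the hypothesis of (c) for $Y$. The case $k=3$ gives an isomorphism of all stalks at $z_0$, and hence everywhere. In both cases (1) yields $H^*(\hat F_x)\cong H^*(F)$.

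Return to the original $F_x$. Its cohomology is the part of $H^*(F)$ invariant under the monodromy of $L$. If $k=3$, this monodromy preserves the orientation of $F$. So $F_x$ is equivalent to an orientable surface, finitely covered by a surface with the cohomology of $F$. Both are spheres or both are tori. Lemma 1 and (b) now give $H^*(F_x)\cong H^*(F)$.

**Step 7. Proof of (d).** We treat $k\ge2$ before $k=1$, and may assume that $F_x$ is not contractible.

A soul of codimension one occurs only for $k=1$, and we claim that it then lies in $\partial Y$. Otherwise the strained points of $S$ are strained in $Y$, because an interior $(\dim Y-1)$-strained point is fully strained [BGP, 12.8]. The remaining points of $S$ form a set of dimension $\le l-2$. With coefficients $\mathbb Z_2$, the top term $H^l(S;\mathcal H^t)$ of (1) is then nonzero. As $l+t=4$, this contradicts the hypothesis.

Next, the conclusion of Lemma 5 has an analogue for $(\dim Y,l)=(3,2)$. Doubling along the compact boundary component $S$ and applying the splitting theorem gives $Y=S\times[0,\infty)$. By (b), $\mathcal H^2|_S=0$. If the regular fiber of $Y$ is a sphere, then $\mathcal H^1=0$ by Lemma 1.

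Suppose the regular fiber is a torus, and consider the disk $\Sigma=\Sigma_sY$. By (c), the sheaves over its interior are locally constant with the stalks of a torus. Over its boundary, (F3) and (b) give fibers with $\chi=0$ and $H^2=0$. There $\mathcal H^1$ is a local system of rank one. Thus $2\chi(F_s)=\chi(M(\Sigma))=0$, and $\mathcal H^1|_S$ is a local system of rank one.

Three possibilities remain.

*First, $l\ge2$ and $\mathcal H^1|_S=0$.* Then $H^*(F_x)=H^*(S;R)$, where $S$ is a closed nonnegatively curved manifold of dimension $2$ or $3$. Everything is clear unless $S$ is a nonorientable $3$-manifold. In that case $b_2=b_1-1$. If $b_1=1$, it is of type $S^1$. If $b_1\ge2$, the splitting theorem makes it flat. It is then a nonorientable circle bundle over $T^2$, and is of type $T^2$.

*Second, $l=2$ and $\mathcal L=\mathcal H^1|_S$ is a local system of rank one.* Then $\chi(F_x)=0$, and $H^3(F_x)=H^2(S;\mathcal L)$ is $0$ or $R$. Suppose it is zero. The differential $H^0(S;\mathcal L)\to H^2(S;R)$ vanishes, since its source and target cannot both be nonzero. The cohomology of $F_x$ is therefore free. It is of type $T^2$ if $S$ is a torus, or if $S$ is a Klein bottle and $\mathcal L$ is trivial. Otherwise it is of type $S^1$.

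*Third, $l=1$.* Then $F_x$ is the mapping torus of a self-equivalence $\phi$ of $F_s$, so $\chi(F_x)=0$. The fiber $F_s$ is of one of the four types. This follows from (a) if $\dim Y\ge3$, and from (b) and the case $k=2$ if $\dim Y=2$. As $\phi^*=\pm1$ on $H^2(F_s)$, the Wang sequence shows that $H^3(F_x)$ is $0$ or $R$ and that the higher groups vanish.

Suppose in addition that $k\ge2$ and $H^3(F_x)=0$. Then $\phi^*$ is an involution on $H^1(F_s)$ whose invariants have rank $\le1$. This is clear unless $F_s$ is a torus. For a torus the monodromy has determinant $-1$, and the virtual nilpotency of $\pi_1(F_x)$ forces its eigenvalues to be $1$ and $-1$. Hence $F_x$ is of type $S^1$ or $T^2$.

**Step 8. Proof of (e).** By (b) and (d), both $F_x$ and $F_y$ are of one of the four types. If $F_x$ is of type point or $S^1$, there is nothing to prove. If it is of type $T^2$, Lemma 1 shows that $F_y$ is too, and that restriction is an isomorphism on $H^1$. It is then an isomorphism on $H^2$. So let $F_x$ be of type $S^2$.

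The circle of radius $|xy|$ about $x$ is an arc from $y$ to another boundary point $y'$, with interior in $X_0$. Let $B\simeq F_x$ be the lifted closed ball of that radius. Cutting its boundary along a regular fiber gives $L=P\cup_FP'$. Applying (1) to the two halves of the arc gives $H^*(P)=H^*(F_y)$ and $H^*(P')=H^*(F_{y'})$. Since
$$\chi(P)+\chi(P')=\chi(L)=2\chi(B)=4,$$
both $P$ and $P'$ are of type $S^2$.

Duality gives an exact sequence
$$0\to H^2(B)\to H^2(L)\to H_2(B)\to0 .$$
So $H^2(L)$ is free of rank two, and the generator of $H^2(B)$ restricts to a primitive class $\alpha$ with $\alpha^2=0$. As $2$ is a unit, we can complete $\alpha$ to a basis $\alpha,\beta$ with $\alpha\cdot\beta=1$ and $\beta^2=0$.

The generator of $H_2(P)$ is primitive in $H_2(L)$, because $H_3(L,P)=0$ and $H_2(L,P)\cong H^2(P')$ is free. Write its Poincaré dual as $c\alpha+d\beta$. Then the map in (e) is multiplication by $d$. The self-intersection of this class is $2cd$, so the sequence of the pair $(P,F)$ gives
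$$H^2(F)=R/(2cd).$$

Suppose that $d$ is neither zero nor a unit. Primitivity gives $c\ne0$. Hence
$$H^2(F)\ \text{is torsion, and}\ H^2(F_x)\to H^2(F)\ \text{has cokernel}\ R/d\ne0.\tag{5}$$
We show that no blow-up at $x$ is compatible with (5). Note that $l\ge2$, because $H^1(F_x)=0$.

If $\dim C\ge3$, then $\dim C=3$ by (F1), since $H^2(F_x)\neq0$. By (b) applied to $C$, the map $H^2(F_x)\to H^2(F')=R$ is an isomorphism. By Lemma 4(ii), it factors through the torsion module $H^2(F)$. This is impossible.

If $\dim C=2$ and $\dim Y=5$, then $H^2(F)$ is torsion-free by Lemma 4(iii). This also contradicts (5).

The remaining case is $\dim C=2$, $\dim Y=4$ and $l=2$. Since $\chi(F_x)=2$, Lemma 5 gives $\mathcal H^1|_S=0$, so that $H^2(F_x)=H^2(S;R)=R$. Apply Lemma 6. The surface $Z$ has $b_2\le1$, so by the transfer $H^2(S;R)\to H^2(Z;R)$ is an isomorphism.

By (1), the cokernel of $H^2(Z;R)\to H^2(F)$ embeds in $H^1(Z;\mathcal H^1)$, which is free by Lemma 2. As $H^2(F)$ is torsion, this cokernel is zero. Thus $H^2(F_x)\to H^2(F)$ is onto, again contradicting (5).

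Hence $d$ is zero or a unit. This proves (e) and completes the proof of Theorem 3. ∎
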